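\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,enumerate}
\usepackage[margin=2cm]{geometry}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\dlog}{d\log}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{K-moduli of linear sections of Grassmannians of lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq4$, we find all K-polystable degenerations of smooth codimension two linear sections of $\Gr(2,2n)$, and show that their K-moduli space is the GIT moduli space of binary forms of degree $n$. We also prove that a general linear section of codimension $3\leq c\leq n$ is K-stable.
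\end{abstract}

\maketitle

\section{Introduction}

K-polystable Fano varieties are parametrised by projective moduli spaces \cite{Xu}, but few of these spaces are known explicitly in arbitrary dimension. The model case is that of intersections of two quadrics. The smooth ones are K\"ahler--Einstein by \cite{AGP}, and their K-moduli space was identified with a GIT quotient in \cite{SS}. For complete intersections in other homogeneous spaces, even the general member can be K-unstable, as happens for linear sections of $\Gr(2,5)$ of codimension one and two \cite{Fuj17}. We refer to \cite{XZ} for the corresponding problems in projective space.

In this paper we study linear sections of $\Gr(2,2n)$, where $n\geq4$ is fixed throughout and the ground field is $\C$. Smooth hyperplane sections are homogeneous. Smooth sections of codimension two are the \emph{bisymplectic Grassmannians of planes} of \cite{Ben}. They are Fano manifolds of dimension $4n-6$, Picard rank one and index $2n-2$, and they have moduli. To our knowledge, it was not known whether any section of codimension $2\leq c\leq n$ is K-semistable.

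\begin{definition}
Write $W=\C^{2n}=W_1\oplus\dots\oplus W_n$ with $\dim W_i=2$, and let $\omega_i\in\wedge^2W^*$ be the pullback of an area form on $W_i$. For $p=(p_1,\dots,p_n)\in(\P^1)^n$, with $p_i=[s_i:t_i]$ not all equal, put
$$X_p=\Big\{\textstyle\sum s_i\omega_i=\sum t_i\omega_i=0\Big\}\subset\Gr(2,W).$$
Let $M^{\mathrm{K}}$ be the moduli space of K-polystable $\Q$-Fano varieties with the same dimension and volume as $X_p$.
\end{definition}

Recall that $p$ is GIT-semistable if at most $n/2$ of its points coincide. It is GIT-polystable if fewer than $n/2$ coincide, or if it consists of two points taken $n/2$ times each.

\begin{theorem}\label{theorem:main}
Every smooth codimension two linear section of $\Gr(2,2n)$ is K-polystable. These varieties form a dense subset of a connected component of $M^{\mathrm K}$, and $p\mapsto[X_p]$ induces an isomorphism of
$$B_n:=\P(\mathrm{Sym}^n\C^2)/\!\!/\SL_2$$
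onto this component. Its points parametrise the varieties $X_p$ with $p$ GIT-polystable:
\begin{itemize}
\item off the discriminant divisor, $X_p$ is smooth;
\item on the discriminant divisor, $X_p$ has Gorenstein canonical singularities. Its singular locus consists of one symplectic Grassmannian of planes in $\bigoplus_{p_i=z}W_i$ for each multiple point $z$ of $p$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{theorem:general}
If $3\leq c\leq n$, then a general linear section of $\Gr(2,2n)$ of codimension $c$ is K-stable.
\end{theorem}

By the Yau--Tian--Donaldson correspondence, the smooth varieties in both theorems admit K\"ahler--Einstein metrics. We do not treat the remaining Fano range $n<c<2n$, nor the Grassmannians $\Gr(2,2n+1)$.

\medskip
\noindent\textbf{Structure of the paper}. In Section \ref{section:families} we attach a linear section $X_L$ to each subspace $L\subset\C^n$, and describe its coordinate ring as a module over $G=\prod\SL(W_i)$.

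In Section \ref{section:K} we prove that $X_L$ is K-polystable whenever $L$ is polystable for the diagonal torus (Theorem \ref{theorem:diagonal}). The most degenerate section $X_0$ carries an action of the symmetric group, and we treat it first, using the connectedness of non-klt loci. For arbitrary $L$, we split the log discrepancy of a $G$-invariant valuation into two parts. One part is controlled by the K-semistability of $X_0$, and the other by a Wronskian on $L$. This splitting is in the spirit of the product theorem of \cite{Zhu20}, and the condition on $L$ is the one which governs hyperplane arrangements in \cite{Fuj21}.

In Section \ref{section:deformation} we show that the deformations of $X_L$ are unobstructed and deduce both theorems. We identify the moduli component as in \cite{Mal}: an explicit K-polystable family gives a bijection onto it from a projective variety, unobstructedness makes it normal, and Zariski's Main Theorem applies.

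\section{The varieties $X_L$}\label{section:families}

Let $M=\Hom(\C^2,W)$. We write a point of $M$ as $n$ pairs of vectors $u_i,b_i\in\C^2$, and call $(u_i,b_i)$ the $i$-th \emph{block}. The group $\GL_2$ acts on all $2n$ vectors at once, while $\SL(W_i)$ replaces $u_i,b_i$ by linear combinations of them. The Grassmannian is the quotient by $\GL_2$ of the rank two locus $M^\circ$. We write $[\ ,\ ]$ for the determinant, so that $\omega_i$ becomes the function $x_i=[u_i,b_i]$.

\begin{definition}
For a subspace $L\subset\C^n$ of dimension $\ell=n-c<n$, put
$$Y_L=\{(x_1,\dots,x_n)\in L\}\subset M,\qquad X_L=(Y_L\cap M^\circ)/\GL_2.$$
Thus $X_L$ is cut out by a $c$-dimensional space $L^\perp\subset\langle\omega_1,\dots,\omega_n\rangle$.

A subset $I\subset\{1,\dots,n\}$ is a \emph{basis} if the $x_i$ with $i\in I$ form a basis of $L^*$. We call $L$ \emph{semistable} if there are numbers $\mu_I\geq0$, indexed by the bases, such that
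\begin{equation}\label{eq:balanced}
\sum_I\mu_I=1,\qquad\sum_{I\ni i}\mu_I=\frac\ell n\quad\text{for all }i.
\end{equation}
We call $L$ \emph{polystable} if all the $\mu_I$ can be taken positive.
\end{definition}

These are the usual GIT conditions on the Pl\"ucker vector of $L$ for the diagonal torus of $\SL_n$. A general $L$ is polystable, and so is $L=0$. For $c=2$, the Pl\"ucker coordinates of $L$ are the numbers $\pm(s_it_j-s_jt_i)$. By the Gelfand--MacPherson correspondence, the two conditions then agree with those for $p\in(\P^1)^n$.

\begin{lemma}\label{lemma:Fano}
The scheme $X_L$ is a Gorenstein canonical Fano variety of dimension $3n-4+\ell$, with $-K_{X_L}=\O(n+\ell)$. Its section ring $R=\bigoplus_k H^0(X_L,\O(k))$ equals $\C[Y_L]^{\SL_2}$.
\end{lemma}

\begin{proof}
The morphism $Y_L\to L$ is flat. Its fibres are products of quadrics $\{x_i=\mathrm{const}\}\subset\C^4$, which have rational singularities. By \cite{Elk}, the complete intersection $Y_L$ has rational singularities, and is therefore Gorenstein and canonical. It is irreducible because it is a normal cone. The assertions about $X_L$ follow by descent along the principal $\GL_2$-bundle and by adjunction. Finally, $\C[Y_L]^{\SL_2}$ is the quotient of the Pl\"ucker ring by $L^\perp$, and it is normal.
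\end{proof}

For $\m=(m_1,\dots,m_n)$, let $V_\m$ be the irreducible $G$-module of dimension $d_\m=\prod(m_i+1)$ with highest weight $\m$. Let $P_\m\subset\C[u]=\C[u_1,\dots,u_n]$ be the space of $\SL_2$-invariants of multidegree $\m$. By Cauchy's formula for $2\times2$ matrices, the highest weight vectors in $\C[Y_L]$ form the ring $\C[u]\otimes\C[L]$. Hence
\begin{equation}\label{eq:ring}
R_k=\bigoplus_{p+q=k}\ \bigoplus_{|\m|=2p}V_\m\otimes P_\m\otimes\C[L]_q .
\end{equation}
In particular, the section ring $R^0$ of $X_0$ has graded pieces $R^0_p=\bigoplus_{|\m|=2p}V_\m\otimes P_\m$.

Let $\sigma_i$ be the ratio of the first coordinates of $b_i$ and $u_i$. For any basis $I$, the functions $u,x_I,\sigma$ are birational coordinates on $Y_L$. A direct substitution shows that the residue form generating the canonical sheaf of $Y_L$ is, up to a constant,
\begin{equation}\label{eq:form}
\Omega=du\wedge dx_I\wedge d\sigma,
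\end{equation}
where each factor denotes the wedge product over the corresponding coordinates.

\begin{lemma}\label{lemma:smooth}
The smooth codimension two linear sections of $\Gr(2,W)$ are, up to $\GL(W)$, the varieties $X_p$ with $p_1,\dots,p_n$ distinct. For semistable $p$, the singular locus of $X_p$ is as described in Theorem \ref{theorem:main}.
\end{lemma}

\begin{proof}
The section defined by a pencil of forms is singular at its point $U$ exactly when $U$ lies in the kernel of a nonzero member. This gives the singular locus of $X_p$.

Suppose that the section is smooth. Then the kernel of each degenerate member is a plane on which the other members do not vanish. Hence the Pfaffian of the pencil has $n$ simple roots. The corresponding $n$ kernels are pairwise orthogonal for the whole pencil, so they give the required decomposition of $W$.
\end{proof}

\section{K-polystability of the varieties $X_L$}\label{section:K}

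The aim of this section is the following result.

\begin{theorem}\label{theorem:diagonal}
If $L$ is semistable (resp.\ polystable), then $X_L$ is K-semistable (resp.\ K-polystable).
\end{theorem}

\subsection{Preliminaries}

Let $v$ be a valuation on a function field, and let $P$ be a finite-dimensional space of functions. We write $\wt_v(P)$ for the maximum of $\sum v(f_j)$ over all bases $(f_j)$ of $P$. This is the sum of the jumping numbers of the filtration defined by $v$. For a divisorial valuation $v$ over $X_L$, with log discrepancy $A(v)$, put (see \cite{BJ})
$$S(v)=\lim_{k\to\infty}\frac{\wt_v(R_k)}{k\dim R_k},\qquad\beta(v)=A(v)-(n+\ell)S(v).$$
We use the valuative criterion \cite{Fuj19,Li} in the equivariant form of \cite{Zhu21}. Let a reductive group $\Gamma$ act on $X_L$. Then:
\begin{itemize}
\item $X_L$ is K-semistable if and only if $\beta(v)\geq0$ for all $\Gamma$-invariant divisorial $v$;
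\item $X_L$ is K-polystable if, in addition, every such $v$ with $\beta(v)=0$ is induced by a one-parameter subgroup of $\mathrm{Aut}(X_L)$.
\end{itemize}
For the second statement, recall that a normal test configuration of a K-semistable Fano variety with vanishing Futaki invariant is special \cite{LX}. It is therefore determined by a valuation with $\beta=0$.

It is convenient to compute log discrepancies with differential forms. Let $v$ be a divisorial or trivial valuation on a function field $F$. The forms $\dlog f$ generate a lattice in $\Omega^1_F$ over the valuation ring. It is the stalk of $\Omega^1(\log E)$ at the divisor $E$ defining $v$, and we use it to extend $v$ to forms of all degrees. For a subfield $F'\subset F$, we call a derivation $\delta\colon F'\to F$ \emph{bounded} if $v(\delta f)\geq v(f)$ for all $f\in F'$. We need the following standard facts.
\begin{enumerate}[(a)]
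\item We have $v(\eta\wedge\eta')\geq v(\eta)+v(\eta')$ and $v(df)\geq v(f)$. If $\eta$ generates the canonical sheaf at the centre of $v$, then $v(\eta)=A(v)$.
\item The restriction of $v$ to $F'$ is divisorial or trivial. As the characteristic is zero, a basis of its lattice extends to a basis of the lattice of $v$. Thus the value of a form on $F'$ can be computed in either field, and the bounded derivations form the dual lattice.
\item If $F=\C(y_1,\dots,y_N)$ is purely transcendental and $v(dy_1\wedge\dots\wedge dy_N)=\sum v(y_j)$, then $v$ is monomial in the $y_j$. Indeed, the derivations $y_j\partial/\partial y_j$ are then bounded.
\end{enumerate}

From now on $L$ is semistable, and $v=\mathrm{ord}_E$ is a $G$-invariant divisorial valuation over $X_L$. Pull back the principal $\GL_2$-bundle $Y_L\cap M^\circ$ to a model of $X_L$ containing $E$. The preimage of $E$ defines a $(G\times\GL_2)$-invariant valuation on $\C(Y_L)$, which we also call $v$. It has the same log discrepancy, and takes the same values on each $R_k$. Put
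$$w=v|_{\C(u)},\qquad a=w(du),\qquad b=A(v)-a.$$
So $a$ is the log discrepancy of $w$ over $(\C^2)^n$. By $G$-invariance we have $v(\sigma_i)=0$. Hence \eqref{eq:form} gives, for every basis $I$,
\begin{equation}\label{eq:basis}
a+b\geq v(du\wedge dx_I)\geq a+\sum_{i\in I}v(x_i).
\end{equation}

\begin{lemma}\label{lemma:centre}
We have $w([u_i,u_j])=0$ for some $i\neq j$.
\end{lemma}

\begin{proof}
Take a general point of the centre of $v$ on $Y_L$. It has rank two. If only its $i$-th block were nonzero, then $L$ would contain the $i$-th coordinate vector. Then $i$ would lie in every basis, contradicting \eqref{eq:balanced}.

So two blocks are nonzero, and therefore some $2\times2$ minor taken from two different blocks $i,j$ is nonzero. The four such minors span an irreducible $G$-module containing $[u_i,u_j]$, and the centre is $G$-invariant.
\end{proof}

\begin{lemma}\label{lemma:wedge}
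Suppose that $\ell\geq1$. Then $\sum_{i=1}^n v(x_i)\geq a$. If equality holds, then there are integers $\alpha_i$ such that both coordinates of $u_i$ have value $\alpha_i$, and $v(x_i)=2\alpha_i$.
\end{lemma}

\begin{proof}
The derivations $u_i\cdot\partial_{u_i}$ and $b_i\cdot\partial_{u_i}$ from $\C(u)$ to $\C(Y_L)$ come from the Lie algebra of $G$, so they are bounded. Contracting $du$ with all $2n$ of them gives $\pm x_1\cdots x_n$. This proves the inequality.

If equality holds, these derivations form a basis of the lattice of bounded derivations $\C(u)\to\C(Y_L)$. This lattice is then the direct sum of $n$ lattices, the $i$-th one consisting of combinations of the two components of $\partial_{u_i}$. For $g\in\mathfrak{gl}_2$, the derivation $\sum_i(gu_i)\cdot\partial_{u_i}$ is bounded, hence so is each of its terms.

It follows that the filtration of $\C[u]$ by $w$ is stable under $\mathfrak{gl}_2^{\oplus n}$. Thus $w$ is monomial, with one weight $\alpha_i$ for both coordinates of $u_i$, and $a=2\sum\alpha_i$. By $G$-invariance, the coordinates of $b_i$ also have value $\alpha_i$. So $v(x_i)\geq2\alpha_i$ for all $i$, and all these inequalities must be equalities.
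\end{proof}

\begin{lemma}\label{lemma:wronskian}
Suppose that $\ell\geq1$. Let $P\subset\C[u]$ be a finite-dimensional subspace, and put $N_q=\dim\C[L]_q$. Then
$$\wt_v\big(P\otimes\C[L]_q\big)\leq N_q\Big(\wt_w(P)+\frac{qb}{\ell}\dim P\Big).$$
\end{lemma}

\begin{proof}
Renumber so that $\{1,\dots,\ell\}$ is a basis. Put $K=\C(u)$ and $N=N_q$, and let $e_1,\dots,e_N$ be the monomials of degree $q$ in $x_1,\dots,x_\ell$. Define
$$\lambda_j=\sup\Big\{v(s)\ \Big|\ s\in e_j+\textstyle\sum_{i<j}Ke_i\Big\}.$$
Filter $P\otimes\C[L]_q$ by the subspaces $P\otimes\langle e_1,\dots,e_j\rangle$. An element with nonzero image $f\otimes e_j$ in the $j$-th quotient has value at most $w(f)+\lambda_j$. The sum of jumping numbers is additive on subspaces and quotients, so
$$\wt_v\big(P\otimes\C[L]_q\big)\leq N\wt_w(P)+\dim P\cdot\sum_j\lambda_j.$$
It remains to prove that $\sum v(s_j)\leq Nqb/\ell$ for any choice of $s_j\in e_j+\sum_{i<j}Ke_i$.

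Put $y_i=x_i/x_1$ for $2\leq i\leq\ell$. Choose a basis $\delta_2,\dots,\delta_\ell$ of the lattice of bounded $K$-linear derivations of $K(y)$, and let $J=\det(\delta_iy_j)$. By (b), we have $v(J)=v(du\wedge dy)-a$. Since $dx_1\wedge\dots\wedge dx_\ell=x_1^\ell\,\dlog x_1\wedge dy$, the first inequality of \eqref{eq:basis} gives
\begin{equation}\label{eq:J}
\ell v(x_1)+v(J)\leq b.
\end{equation}

The functions $f_j=s_j/x_1^q$ form a $K$-basis of the polynomials of degree at most $q$ in $y$, unitriangular with respect to the monomials. Consider the $N\times N$ matrix $(\delta^\gamma f_j)$, where $\delta^\gamma=\delta_2^{\gamma_2}\cdots\delta_\ell^{\gamma_\ell}$ and $|\gamma|\leq q$. The operators $\delta^\gamma$ are expressed in terms of the $\partial_y^\gamma$ by a block triangular matrix, whose diagonal blocks are the symmetric powers of $(\delta_iy_j)$. Therefore
$$\det(\delta^\gamma f_j)=\kappa\, J^{Nq/\ell}\qquad\text{for some }\kappa\in\C^*.$$
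As the $\delta_i$ are bounded, this gives $\sum v(f_j)\leq (Nq/\ell)\,v(J)$. Adding $Nq\,v(x_1)$ to both sides and using \eqref{eq:J} completes the proof.
\end{proof}

\subsection{The case $L=0$}

\begin{lemma}\label{lemma:symmetric}
Let $\Delta$ be an effective $\Q$-divisor on $(\P^1)^n$ which is invariant under $\SL_2\times\mathfrak S_n$ and has degree less than $2$ on each factor. Then $((\P^1)^n,\Delta)$ is klt at every point with pairwise distinct coordinates.
\end{lemma}

\begin{proof}
Suppose that an irreducible component $C$ of the non-klt locus contains such a point, and put $e=\dim C$. After permuting the factors, $C$ dominates the product of the first $e$ of them. Let $F\cong(\P^1)^{n-e}$ be a general fibre of this projection.

The non-klt locus of $(F,\Delta|_F)$ is the restriction of that of $((\P^1)^n,\Delta)$. It therefore has an isolated point $z\in C\cap F$, and $z$ has pairwise distinct coordinates. On the other hand, $-(K_F+\Delta|_F)$ is ample, so this locus is connected by the Koll\'ar--Shokurov theorem. Hence it equals $\{z\}$. It is also invariant under permutations of the last $n-e$ coordinates, which forces $n-e=1$.

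Thus $\Delta$ has a component of coefficient at least $1$. The reduced sum of all such components is invariant. Its degrees on the factors are equal, positive and less than $2$, so they are all $1$. Its equation is then a nonzero $\SL_2$-invariant tensor in $(\C^2)^{\otimes n}$ which is either symmetric or alternating. No such tensor exists, since $\mathrm{Sym}^n\C^2$ is a nontrivial irreducible module and $\wedge^n\C^2=0$.
\end{proof}

\begin{lemma}\label{lemma:zero}
The variety $X_0$ is K-polystable.
\end{lemma}

\begin{proof}
Let $v$ be invariant under $G\rtimes\mathfrak S_n$. We claim that $v(s)\leq kA(v)/n$ for every nonzero $s\in R^0_k$ with $k>0$. The filtration by $v$ is $G$-stable, so it is enough to consider $s\in P_\m$ with $|\m|=2k$.

If the claim fails for $s$, choose a rational number $t$ with $A(v)/w(s)<t<n/k$, and put
$$\Delta=\frac t{n!}\sum_{\pi\in\mathfrak S_n}\mathrm{div}(\pi^*s).$$
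On $(\P^1)^n$, this is an invariant divisor of degree $2kt/n<2$ on each factor. On $(\C^2)^n$, we have $w(\Delta)=t\,w(s)>A(v)\geq a$, so the pair is not log canonical at the centre of $w$. By Lemma \ref{lemma:centre} and symmetry, this centre meets the open set where the vectors $u_i$ are pairwise independent. This set is a torus bundle over the locus of distinct points in $(\P^1)^n$, which contradicts Lemma \ref{lemma:symmetric}.

The invariant $S(v)$ is strictly smaller than the pseudo-effective threshold $\sup v(s)/k$. So the claim gives $\beta(v)>0$.
\end{proof}

We return to an arbitrary semistable $L$, and a valuation $v$ which is only $G$-invariant.

\begin{lemma}\label{lemma:transfer}
We have
$$\limsup_{p\to\infty}\ \frac1{p\dim R^0_p}\sum_{|\m|=2p}d_\m\,\wt_w(P_\m)\leq\frac an .$$
\end{lemma}

\begin{proof}
On $Y_0$ we have $b_i=\sigma_iu_i$ and $\C(Y_0)=\C(u,\sigma)$. Let $\tilde w$ be the Gauss extension of $w$ for which the $\sigma_i$ have weight zero. It is nonnegative on $\C[Y_0]$, and $\tilde w(\Omega)=a$. For $f\in P_\m$, the submodule $V_\m\otimes f$ consists of products of $f$ with polynomials in $\sigma$. So $\tilde w$ takes the value $w(f)$ on its nonzero elements, and
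$$\wt_{\tilde w}(R^0_p)\geq\sum_{|\m|=2p}d_\m\,\wt_w(P_\m).$$

Choose $i,j$ as in Lemma \ref{lemma:centre}. The open set $\{[u_i,u_j]\neq0\}\subset Y_0$ contains the centre of $\tilde w$. It is the product of an affine open subset of $X_0$ with $\GL_2$, the second factor having coordinates $(u_i,u_j)$. Let $v_0$ be the restriction of $\tilde w$ to $\C(X_0)$. The coordinates on $\GL_2$ have nonnegative value, so $A(v_0)\leq a$ by (a) and (b). Since $\tilde w([u_i,u_j])=0$, the valuations $v_0$ and $\tilde w$ define the same filtration of $R^0$.

By Lemma \ref{lemma:zero} and the valuative criterion for the trivial group, $nS(v_0)\leq A(v_0)\leq a$. This also holds when $v_0$ is trivial, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:diagonal}}

By Lemma \ref{lemma:zero}, we may assume that $\ell\geq1$. Let $v$ be $G$-invariant. Each step of the filtration of $R_k$ is a $G$-submodule, and is thus determined by its highest weight vectors. So \eqref{eq:ring} and Lemma \ref{lemma:wronskian} give
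\begin{align*}
\wt_v(R_k)&=\sum_{p+q=k}\ \sum_{|\m|=2p}d_\m\,\wt_v\big(P_\m\otimes\C[L]_q\big)\\
&\leq\sum_{p+q=k}N_q\Big(\sum_{|\m|=2p}d_\m\,\wt_w(P_\m)+\frac{qb}\ell\dim R^0_p\Big).
\end{align*}
The numbers $\dim R^0_p$ and $N_q$ are asymptotic to constant multiples of $p^{3n-4}$ and $q^{\ell-1}$. Hence the averages of $p/k$ and $q/k$, weighted by $N_q\dim R^0_p$, converge to
$$\frac{3n-3}{3n-3+\ell}\qquad\text{and}\qquad\frac{\ell}{3n-3+\ell},$$
respectively. Lemma \ref{lemma:transfer} now yields
$$S(v)\leq\frac1{3n-3+\ell}\Big(\frac{3n-3}{n}\,a+b\Big).$$
Substituting this into $\beta(v)=a+b-(n+\ell)S(v)$, we obtain
\begin{equation}\label{eq:beta}
\beta(v)\geq\frac{2n-3}{3n-3+\ell}\Big(b-\frac\ell n\,a\Big).
\end{equation}
On the other hand, averaging \eqref{eq:basis} with the weights \eqref{eq:balanced} and applying Lemma \ref{lemma:wedge} gives
\begin{equation}\label{eq:chain}
b\geq\sum_I\mu_I\sum_{i\in I}v(x_i)=\frac\ell n\sum_{i=1}^nv(x_i)\geq\frac\ell n\,a.
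\end{equation}
Thus $\beta(v)\geq0$, and $X_L$ is K-semistable.

Suppose now that $L$ is polystable and $\beta(v)=0$. Then both inequalities in \eqref{eq:chain} are equalities. Let $\alpha_i$ be the integers from Lemma \ref{lemma:wedge}, so that $a=2\sum_i\alpha_i$. As all $\mu_I$ are positive, we have $2\sum_{i\in I}\alpha_i=b$ for every basis $I$.

Let $\lambda$ be the one-parameter subgroup acting on $W_i$ with weight $\alpha_i$. All nonzero Pl\"ucker coordinates of $L$ have the same weight under $\lambda$, so $\lambda$ preserves $L$ and acts on $X_L$. Moreover, $v(\Omega)=a+b$ is the sum of the values of the coordinates $u,x_I,\sigma$. By (c), $v$ is monomial in these coordinates. They are eigenfunctions of $\lambda$ whose weights $\alpha_i,2\alpha_i,0$ equal their values, so $v$ is induced by $\lambda$. Therefore $X_L$ is K-polystable.\qed

\section{Deformation theory of the linear sections}\label{section:deformation}

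We first show that $X_L$ has no deformations other than linear sections. Since $X_L$ is Gorenstein, all its deformations are $\Q$-Gorenstein.

\begin{lemma}\label{lemma:unobstructed}
The deformations of $X=X_L$ are unobstructed, and there is an exact sequence
$$0\to\mathfrak{aut}(X)\to\mathfrak{sl}(W)\to\Hom\big(L^\perp,\wedge^2W^*/L^\perp\big)\to\mathrm{Ext}^1(\Omega^1_X,\O_X)\to0.$$
In particular, the family of codimension $c$ linear sections is versal at $X$.
\end{lemma}

\begin{proof}
Let $T$ be the tangent bundle of $\Gr(2,W)$. The shifted weight attached to $T(-j)$ by Bott's theorem is
$$(2n-j,\ 2n-2-j,\ 2n-3,\ 2n-4,\ \dots,\ 1,\ -1).$$
It has a repeated entry when $1\leq j\leq2n-3$, so $T(-j)$ is acyclic in this range. As $c\leq n\leq2n-3$, the Koszul resolution shows that $H^0(T|_X)=\mathfrak{sl}(W)$ and that $T|_X$ has no higher cohomology. The normal bundle $\O_X(1)^{\oplus c}$ has no higher cohomology either, by Kawamata--Viehweg vanishing.

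Applying $\Hom(-,\O_X)$ to the conormal sequence gives the stated sequence, together with $\mathrm{Ext}^2(\Omega^1_X,\O_X)=0$. This group contains the obstructions, because $X$ is a reduced local complete intersection.
\end{proof}

Next we recover the pencil from the variety. The argument uses maximal linear subspaces, as in Chow's description of the automorphisms of a Grassmannian. Automorphisms of linear sections are studied in \cite{PV}.

\begin{lemma}\label{lemma:torelli}
Let $p,p'$ be semistable. If $X_p\cong X_{p'}$, then $p$ and $p'$ differ by an element of $\SL_2\times\mathfrak S_n$.
\end{lemma}

\begin{proof}
Write $X=X_p$ and $X'=X_{p'}$, and let $\psi\colon X\to X'$ be an isomorphism. The Picard group of a klt Fano variety is torsion-free. So $\psi$ preserves $\O(1)$, and is linear.

For $y\in\P(W)$, put $\Pi_y=\{U\in X\mid y\subset U\}$, and define $\Pi'_y\subset X'$ in the same way. The set $\Pi_y$ is a linear space of dimension $2n-4\geq4$, unless $y$ lies in the kernel of a member of the pencil. In that case it has dimension $2n-3$. By semistability, such $y$ form a locus of dimension at most $n-1$.

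Every linear subspace of $\Gr(2,W)$ of dimension at least three consists of planes through a unique $y$. Hence the $\Pi_y$ are exactly the maximal linear subspaces of $X$ of dimension at least three. There is therefore a bijection $g$ of $\P(W)$ with $\psi(\Pi_y)=\Pi'_{g(y)}$. Its graph is constructible, so it agrees with a birational map on a dense open set. By construction, it sends each line $\P(U)$ with $U\in X$ to the line $\P(\psi(U))$.

By the dimensions found above, a subset of $\P(W)$ of codimension at least two has preimage of dimension at most $4n-7$ in $\{(y,U)\mid y\subset U\in X\}$. Since $\dim X=4n-6$, a general line $\P(U)$ avoids the indeterminacy locus of the birational map. It is sent birationally onto a line, so the map is linear. Thus $\psi$ is induced by an element of $\GL(W)$.

This element identifies the two pencils, which are the spaces of linear equations of $X$ and $X'$. It therefore identifies their Pfaffians, and the Pfaffian of the first pencil is the binary form $\prod_i(s_i\xi+t_i\eta)$.
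\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Smooth sections are K-polystable by Lemma \ref{lemma:smooth} and Theorem \ref{theorem:diagonal}.

Let $\mathscr U\subset(\C^2\setminus0)^n$ be the set of tuples $(s_i,t_i)$ for which $p$ is semistable. The varieties $X_p$ form a flat family of Gorenstein K-semistable Fano varieties over $\mathscr U$, which gives a morphism $\mathscr U\to M^{\mathrm K}$. It is constant on the orbits of $\GL_2\times\big((\C^*)^n\rtimes\mathfrak S_n\big)$, so it descends to a morphism
$$\varphi\colon B_n\to M^{\mathrm K}.$$
Every point of $B_n$ is represented by a polystable $p$, for which $X_p$ is K-polystable by Theorem \ref{theorem:diagonal}. Hence $\varphi$ is injective by Lemma \ref{lemma:torelli}. Its image is closed, since $B_n$ is projective.

Fix a polystable $p$. By Lemma \ref{lemma:unobstructed}, the K-moduli stack is smooth at the closed point $[X_p]$. So $M^{\mathrm K}$ is normal near $[X_p]$, by \cite[Theorem 4.16(viii)]{Alp}. The same lemma, together with the openness of K-semistability \cite{Xu}, shows that smooth linear sections are dense in a neighbourhood of $[X_p]$. They lie in the image of $\varphi$ by Lemma \ref{lemma:smooth}, so the image contains this neighbourhood.

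The image of $\varphi$ is therefore a normal connected component of $M^{\mathrm K}$. By Zariski's Main Theorem, $\varphi$ is an isomorphism onto it. The singularities are described by Lemmas \ref{lemma:Fano} and \ref{lemma:smooth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:general}]
Take a general $L$ of codimension $c$, so that $X=X_L$ is K-polystable. Put $T^1=\mathrm{Ext}^1(\Omega^1_X,\O_X)$. By Lemma \ref{lemma:unobstructed} and the \'etale slice theorem \cite{AHR}, the K-moduli stack near $[X]$ is \'etale-locally $[T^1/\mathrm{Aut}(X)]$, compatibly with closed points and stabilisers. K-stable varieties are the closed points with finite stabiliser.

We show that a general vector of $T^1$ is stable, that is, has closed orbit and finite stabiliser. Then $X$ deforms to a K-stable linear section, and the theorem follows from the openness of K-stability \cite{Xu}.

For $i<j$, put
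$$N_{ij}=\Big\{\textstyle\sum_k z_k\omega_k\in L^\perp\ \Big|\ z_i=z_j=0\Big\},$$
which has dimension $c-2\geq1$. The off-diagonal blocks $(i,j)$ and $(j,i)$ of $\mathfrak{sl}(W)$ map isomorphically onto the space of homomorphisms
$$\textstyle\sum_k z_k\omega_k\mapsto z_i\theta+z_j\theta',\qquad\theta,\theta'\in W_i^*\otimes W_j^*.$$
By Lemma \ref{lemma:unobstructed}, it follows that $\mathrm{Aut}^0(X)$ consists of block diagonal matrices, and that $T^1$ has the equivariant quotient
$$\bigoplus_{i<j}\Hom\big(N_{ij},W_i^*\otimes W_j^*\big).$$
If $c<n$, all Pl\"ucker coordinates of $L$ are nonzero, so $\mathrm{Aut}^0(X)$ is the image of $G$. If $c=n$, it is the image of $\prod\GL(W_i)$.

Let $\phi=(\phi_{ij})$ be a general vector of this quotient, and suppose that it has a limit under a one-parameter subgroup $\lambda$. By the Hilbert--Mumford criterion, it suffices to show that $\lambda$ is trivial in $\mathrm{Aut}(X)$.

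If $c=n$, let $\tau_i$ be the weight of $\lambda$ on $\wedge^2W_i$. For distinct $i,j,k$, the semi-invariant $\det\phi_{ij}(\omega_k)$ is nonzero, and has weight $2\tau_k-\tau_i-\tau_j$ up to an overall sign. These numbers take both signs unless all $\tau_i$ are equal. So in all cases we may assume, after passing to a multiple, that $\lambda$ lies in $G$.

Evaluate each $\phi_{ij}$ on a fixed nonzero element of $N_{ij}$. Using the area forms, we obtain general isomorphisms $W_i\to W_j$. Since their limits exist, $\lambda$ has the same weights $\pm\nu$ on every $W_i$. If $\nu\neq0$, these isomorphisms must also identify the lines of positive weight in the $W_i$. Then the two automorphisms of $W_1$ obtained by going around the triangles $123$ and $124$ have a common eigenvector. This is false for general $\phi$. Hence $\nu=0$, and $\lambda$ is trivial.
\end{proof}

\end{document}
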